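\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\vec{\mathcal{H}}}
\newcommand{\on}{\overline{\nabla}}
\newcommand{\Rm}{\overline{\mathrm{Rm}}}
\newcommand{\Ric}{\overline{\mathrm{Ric}}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE Mean curvature flow of untrapped surfaces in a spacetime and the outermost extremal surface\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
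\end{center}

\begin{abstract}
We study the full codimension-$2$ mean curvature flow in a $3+1$-dimensional spacetime satisfying the null energy condition. Starting from any untrapped surface that bounds a region with compact domain of dependence, we construct a weak solution for all times, which agrees with the smooth flow while the latter exists. The solution either vanishes in finite time or converges to a smooth, embedded surface with vanishing mean curvature vector that encloses all other such surfaces. No symmetry, convexity or smallness is assumed.
\end{abstract}

\section{Introduction}
A mean convex surface bounding a compact region of a Riemannian $3$-manifold can be moved by its mean curvature for all time, if singularities are treated in a weak formulation. White \cite{white} proved that this flow either disappears in finite time or settles down to a smooth minimal surface, the outermost one in the region.

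A spacelike surface in a spacetime has codimension $2$, and its mean curvature flow
\begin{equation}\label{mcf}
\partial_s x=\HH=-\tfrac12\theta_+\ell_--\tfrac12\theta_-\ell_+
\end{equation}
couples the two null expansions $\theta_\pm$. Area is not monotone in general, Huisken's monotonicity formula has no sign, and tangent planes may become null. Most previous work therefore confines the surface to a given hypersurface and retains one expansion. For spacelike hypersurfaces this was proposed by Tod \cite{tod} and developed by Bourni--Moore \cite{bm}. For null hypersurfaces it is the flow of Roesch--Scheuer \cite{rs}, see also \cite{ls}, which Wolff \cite{wolff} identified with $2d$-Ricci flow on the Minkowski lightcone. The results on \eqref{mcf} itself that we know of concern flat space. The closest is the theorem of Andrews--Zhou \cite{az} that spacelike-convex submanifolds shrink to round points; see \cite{hm} for curves.

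The stationary points of \eqref{mcf} are the \emph{extremal surfaces}, $\theta_+=\theta_-=0$. Their areas are the holographic entropies of Hubeny--Rangamani--Takayanagi \cite{hrt}, and the outermost one is central to \cite{eps}. They are saddle points of area. Their existence is usually argued from Wall's maximin construction \cite{wall}, which does not establish regularity. Rangamani--Takayanagi \cite[Chapter 6]{rt} suggested looking for a Lorentzian version of mean curvature flow that locates them.

In this paper, we show that \eqref{mcf} does so. Let the spacetime satisfy the null energy condition, and let $\Sigma_0$ be an untrapped surface bounding a region with compact domain of dependence. We construct a weak solution of \eqref{mcf} for all times, in the form of a shrinking family of compact spacetime regions (Theorem \ref{thm_weak}). We then prove that \emph{the flow either vanishes in finite time, or converges in the Hausdorff sense to the domain of dependence of the region enclosed by a smooth, embedded extremal surface, and that this limit contains every closed extremal surface inside $\Sigma_0$} (Theorem \ref{thm_main}). The second alternative always occurs if $\Sigma_0$ is disconnected.

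As in \cite{es,ilmanen,bm}, we regularize by translating solutions in one dimension more. As for Jang's equation \cite{sy,am,eichmair}, we add a capillarity term and find the limit surface where the solutions blow up. Here the regularized problem is a system. The null energy condition makes its linearization cooperative, and our main tool is an explicit subsolution of the linearization (Lemma \ref{lem_sub}), a codimension-$2$ relative of Bartnik's gradient estimate \cite{bartnik}. It keeps the solutions spacelike, makes them almost monotone in the regularization parameter, and starts an integral curvature estimate in the style of Schoen--Simon--Yau \cite{ssy}.

Section \ref{sec_prelim} fixes notation and collects the structure equations. We solve the regularized problem in Section \ref{sec_reg} and construct the weak flow in Section \ref{sec_weak}. Section \ref{sec_curv} contains the curvature estimates and Section \ref{sec_conv} the convergence theorem. Section \ref{sec_comments} lists what remains open.

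\section{Preliminaries}\label{sec_prelim}
Let $(M,g)$ be a smooth, oriented, globally hyperbolic $3+1$-spacetime with $\Ric(\ell,\ell)\ge0$ for all null vectors $\ell$, and let $\C$ be a smooth spacelike Cauchy hypersurface. By Bernal--S\'anchez \cite{bs} we may write $M=\R\times\C$ with $\C=\{t=0\}$, where the level sets of $t$ are spacelike Cauchy hypersurfaces orthogonal to $\partial_t$. Let $\pi$ be the projection to $\C$. For $A\subseteq M$ put
\[
J(A)=J^+(A)\cup J^-(A),\qquad I(A)=A\cup I^+(A)\cup I^-(A).
\]
We write $d(x,y)$ for the Lorentzian distance of two causally related points, in either order. The following is assumed throughout.

\begin{ass}\label{ass}
$\Omega\subset\C$ is a compact, connected domain with smooth boundary $\Sigma_0\ne\emptyset$. Both outward null expansions of $\Sigma_0$ are positive, and the domain of dependence $\D=M\setminus I(\C\setminus\Omega)$ is compact.
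\end{ass}

The interior of $\D$ is $\D^\circ=M\setminus J(\C\setminus\Omega^\circ)$, and both sets are causally convex. We also work in $\widehat M=M\times\R$ with the metric $g+dz^2$. Barred symbols refer to $M$ or $\widehat M$, and $\Rm(V,W,V,W)$ has the sign of the sectional curvature. Let $\|\cdot\|$ be a fixed $z$-independent Riemannian norm. All estimates take place over $\D$. The letters $c,C$ denote positive constants which, unless stated otherwise, depend only on $(M,g,t,\Omega)$.

Any unit timelike vector $n$ can be written as $e^rL+e^{-r}L'$ with bounded null vectors $L,L'$. So the energy condition gives
\begin{equation}\label{nec}
\Ric(\ell,\ell)\ge-C\,dz(\ell)^2\ \text{ for null }\ell\in T\widehat M,\qquad G(n,n)\ge-C,
\end{equation}
where $G$ is the Einstein tensor of $M$.

Let $\Gamma$ be a spacelike submanifold of codimension $2$ in $M$ or $\widehat M$, with orthonormal frame $e_i$. Let $\ell_+$ be a future and $\ell_-$ a past null normal with $\ip{\ell_+,\ell_-}=2$. Set
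\[
\chi_\pm=\ip{\on_{\cdot}\ell_\pm,\cdot},\quad \theta_\pm=\operatorname{tr}\chi_\pm,\quad P=\ip{\chi_+,\chi_-},\quad \alpha=\tfrac12\ip{\on\ell_-,\ell_+}.
\]
The second fundamental form is $-\frac12(\chi_+\ell_-+\chi_-\ell_+)$. A choice of scaling of $\ell_\pm$ is called a gauge. On quantities linear in $\ell_\pm$, the gauge covariant derivative is $D=\nabla\pm\alpha$. We define
\[
t_\pm=\pm dt(\ell_\pm)>0,\qquad \beta^2=t_+t_-=|\nabla t|^2+|\ip{\on t,\on t}|\ge c,\qquad A_\pm^2=|\chi_\pm|^2+t_\pm^2 .
\]
The function $\beta$ measures how close $T\Gamma$ is to being null. Write $e_i$ as a multiple of $\ell_\pm$ plus a unit vector annihilated by $dt$. This gives
\begin{equation}\label{frames}
\|\ell_\pm\|+\|e_i\wedge\ell_\pm\|\le Ct_\pm,\qquad \|e_i\|+\|e_i\wedge e_j\|+\|\ell_+\wedge\ell_-\|\le C\beta,
\end{equation}
and hence $|Dt_\pm|\le C\beta A_\pm$. We use \eqref{frames} tacitly to bound ambient tensors. Formulas stated for $+$ also hold with the signs exchanged.

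Given ambient vector fields $X_\pm$, consider the system
\begin{equation}\label{sys}
\theta_\pm=\ip{X_\pm,\ell_\pm}.
\end{equation}

\begin{lem}[Linearization]\label{lem_lin}
Under a normal variation $V$ with $v_\pm=\ip{V,\ell_\pm}$, the quantity $\theta_\pm-\ip{X_\pm,\ell_\pm}$ changes at the rate $-\LL_\pm v$, where
\begin{align*}
\LL_+v&=D_iD_iv_+-\ip{X_+,Dv_+}+\tfrac12\F_+v_-+c_+v_+,\\
\F_+&=|\chi_+|^2+\Ric(\ell_+,\ell_+)+\ip{\on_{\ell_+}X_+,\ell_+},\\
2c_+&=P+\Rm(\ell_+,e_i,\ell_-,e_i)+\ip{\on_{\ell_-}X_+,\ell_+}.
\end{align*}
If $\Gamma$ solves \eqref{sys}, then
\begin{equation}\label{HX}
\HH-X_+^\top=-X_++\tfrac12\ip{X_+-X_-,\ell_-}\ell_+.
\end{equation}
If moreover $V=\on F$ is an ambient gradient and $S=\on^2F$, then $v_\pm=\ip{V,\ell_\pm}$ satisfies
\begin{equation}\label{LV}
\begin{split}
\LL_+v={}&\on_{e_i}S(e_i,\ell_+)+\Rm(V,e_i,\ell_+,e_i)+2\ip{S,\chi_+}\\
&+S(\HH-X_+^\top,\ell_+)+\ip{\on_VX_+,\ell_+}.
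\end{split}
\end{equation}
\end{lem}
\begin{proof}
The first formula combines the usual variation of $\HH$, cf.\ \cite{ams}, with the variation $-Dv_\pm$ of $\ell_\pm$. To check \eqref{HX}, pair it with $e_i$ and $\ell_\pm$. For \eqref{LV}, differentiate $D_iv_+=S(e_i,\ell_+)+\chi_+(e_i,V^\top)$ once more. Then use the Codazzi equation together with $D_j\theta_+=\ip{\on_{e_j}X_+,\ell_+}+\chi_+(e_j,X_+^\top)$.
\end{proof}

\begin{lem}[Simons and Kato]\label{lem_simons}
Let $\dim\Gamma=3$ and $\chi=\chi_+$, and let $\mathcal E$ be the pair of tensors $(D\theta_+,\Rm(e_i,e_j,e_k,\ell_+))$. With $*$ denoting contractions,
\begin{gather*}
\ip{\chi,D_iD_i\chi}=-P|\chi|^2+\tfrac12\big(\theta_-\operatorname{tr}\chi^3+\theta_+\ip{\chi^2,\chi_-}\big)+\Rm|_{T\Gamma}*\chi*\chi+\chi*D\mathcal E,\\
|\ip{\chi,D\chi}|\le|\chi|\big(\sqrt{2/3}\,|D\chi|+C|\mathcal E|\big).
\end{gather*}
\end{lem}
\begin{proof}
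By the Codazzi equation, $D_kD_k\chi_{ij}=[D_k,D_i]\chi_{kj}$ up to derivatives of $\mathcal E$. The normal curvature is antisymmetric and drops out after pairing with $\chi$. In an eigenbasis of $\chi$ with eigenvalues $\lambda_i$, what remains is $\frac12\sum K_{ij}(\lambda_i-\lambda_j)^2$. By the Gauss equation, the sectional curvatures are $K_{ij}=\frac12(\lambda_i\chi_{-,jj}+\lambda_j\chi_{-,ii})+\Rm_{ijij}$. This gives the identity.

Up to $O(|\mathcal E|)$, the tensor $D\chi$ is a totally symmetric, trace free tensor $B$. Since $B_{111}^2\le2\sum_{j,k>1}B_{1jk}^2$, we have $|B(e_1,\cdot,\cdot)|^2\le\frac23|B|^2$ for every unit vector $e_1$. This gives the inequality.
\end{proof}

\section{The regularized flow}\label{sec_reg}
We call $\Gamma=\{(T(x),x,z(x)):x\in\Omega\}\subset\widehat M$ \emph{admissible} if $T,z$ are smooth, $T=0$ on $\Sigma_0$, and the graph of $T$ is spacelike. Let $N\subset M$ be the graph of $T$, extended by zero to all of $\C$. Future causal curves can cross $N$ only upwards, so $N$ is acausal and its part over $\Omega^\circ$ lies in $\D^\circ$. We regard $z$ as a function on $N\cap\D$.

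The normal part of $\partial_z$ is spacelike, so we can orient $\ell_\pm$ such that $\varphi_\pm:=dz(\ell_\pm)>0$. Put
\[
\Phi^2=\varphi_+\varphi_-=1-|\nabla z|^2,\qquad\omega_\pm=D\varphi_\pm/\varphi_\pm=\chi_\pm(\nabla z,\cdot)/\varphi_\pm.
\]
Since $\varphi_+t_--\varphi_-t_+=2\ip{\nabla z,\nabla t}$ and $\varphi_+t_-\cdot\varphi_-t_+\le\beta^2$, we have $\varphi_\pm t_\mp\le C\beta$.

Our parameters are $a\ge a_0$, $\delta=a^{-1/2}$, $0<\tau\le1/a$ and $\sigma\in[0,1]$. The constant $a_0$ will be increased finitely many times. With $m(r)=2-\tanh r$, we set
\begin{equation}\label{X}
X_\pm=\delta\,m(\tau z/a)\,\on e^{\pm\kappa t}+\big(\sigma a-\tau z\pm\Lambda t+(1-\sigma)b_\pm\big)\partial_z .
\end{equation}
The term $a\partial_z$ alone would describe a solution of mean curvature flow translating with speed $a$. The functions $b_\pm$ on $M$ are affine in $\delta$ and are chosen such that $\Omega\times\{0\}$ solves \eqref{sys} for $\sigma=0$. Fix $\kappa$ so large that $\on^2e^{\pm\kappa t}\ge c\|\cdot\|^2$ on causal vectors, and that the trace of $\on^2e^{\kappa t}$ over any spacelike plane of codimension $2$ is at least $c\beta^2-C$. By \eqref{nec} we can then fix $\Lambda$, independently of $a,\tau,\sigma$, such that
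\begin{equation}\label{snec}
\Ric(\ell,\ell)+\ip{\on_\ell X_\pm,\ell}\ge c\delta\|\ell\|^2\quad\text{for null $\ell$ with $dz(\ell)\ge0$, $\pm dt(\ell)>0$.}
\end{equation}
In particular $\F_\pm\ge|\chi_\pm|^2+c\delta t_\pm^2$.

We impose the boundary condition $z=\sigma z_0$. Here $z_0$ is locally constant on $\Sigma_0$, takes values in $\{0,1/\tau\}$, and vanishes on at least one component. The flow corresponds to $z_0=0$; the other choices are needed only for the last assertion of Theorem \ref{thm_main}.

Let $\rho$ be the distance from $\Sigma_0$ in $\Omega$. Fix a collar $\{\rho<\rho_0\}$ whose level sets have null expansions at least $c$, and put $\psi(\rho)=-\rho_0\log(1-\rho/\rho_0)$.

\begin{prop}\label{prop_ex}
For $\sigma=1$ there are admissible solutions $\Gamma_{a,\tau}$ of \eqref{sys}, \eqref{X} with boundary values $z_0$. They depend smoothly on $(a,\tau)$ and satisfy:
\begin{enumerate}
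\item[(i)] $0\le z\le2a/\tau$;
\item[(ii)] $|z(x)-z_0|+d(x,y)\le Ca\,\psi(\rho(y))$ whenever $x\in N$ is causally related to a point $y$ of the collar, with $z_0$ taken on the component next to $y$;
\item[(iii)] $t_\pm/\varphi_\pm\le Cae^{Cz/a}$ and $t_\pm/\varphi_\pm\le Ca^{3/2}/\tau$.
\end{enumerate}
\end{prop}

The proof rests on two comparison principles. For the first, let $\iota=\pm1$ and $y\in\D^\circ$, and define
\[
f_\iota(y)=\iota\min\{\iota z(x)-d(x,y):x\in N\cap J(y)\},\qquad f=f_1.
\]
Thus $f_1(y)$ and $f_{-1}(y)$ are the lowest and highest points of $\{y\}\times\R$ that are causally related to $\Gamma$. They depend continuously on $y$ and $\Gamma$, and they equal $z$ on $N$.

Let $x$ be a minimizer. If $y\notin N$, then $(y,f_\iota(y))$ is not timelike related to $\Gamma$. It is therefore joined to $(x,z(x))$ by a null geodesic normal to $\Gamma$. The tangent $\ell$ of this geodesic equals $\ell_+$ or $\ell_-$ at $x$. Hence $d(x,y)>0$, and $d$ has a smooth lower support function at $(x,y)$. If $y\in N$, the null hypersurfaces generated by $\ell_\pm$ are locally graphs $z=f^\pm$, and $\iota f_\iota=\min(\iota f^+,\iota f^-)$ near $y$; we take for $\ell$ either of $\ell_\pm$.

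In both cases $\iota f_\iota$ has a smooth upper support function at $y$, also under smooth variations $v$ of $\Gamma$. In the sense of this support function,
\begin{equation}\label{supp}
df_\iota=-\ip{\ell,\cdot}/dz(\ell),\qquad \dot f_\iota=v_\pm(x)/\varphi_\pm(x),
\end{equation}
with the sign $\pm$ determined by $\ell$.

\begin{lem}[Touching]\label{lem_touch}
Let $\Gamma$ be an admissible solution, $B\subset\D^\circ$ an immersed spacelike hypersurface and $\zeta\in C^\infty(B)$. Suppose that $\iota(f_\iota-\zeta)$ has a local minimum at $y$, and add a constant to $\zeta$ such that $\zeta(y)=f_\iota(y)$. Then $\ell$ is normal to the graph of $\zeta$ at $(y,\zeta(y))$, and the corresponding expansion of this graph satisfies $\iota(\theta-\ip{X_\pm,\ell})\ge0$.
\end{lem}
\begin{proof}
Take $\iota=1$; the other case is symmetric. If $y\in N$, then $z-f^\pm$ has null gradient everywhere and attains a local maximum on the graph of $\zeta$. The claim follows by taking its Laplacian there.

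Otherwise, no timelike curve joins the graph near $y$ to $\Gamma$. So the null geodesic is normal to both, and its index form is nonnegative \cite[Chapter 10]{oneill}. Evaluate the index form on parallel orthonormal fields orthogonal to $\ell$, corrected by multiples of $\ell$ to be tangent at both ends. Summing gives $\theta(\Gamma)\le\theta-\int\Ric(\ell,\ell)$. Now \eqref{snec} and \eqref{sys} give the claim.
\end{proof}

The second comparison principle is linear. On a solution, \eqref{LV} with $F=z$ and \eqref{HX} give
\begin{gather}
\LL_\pm\varphi=-\tau\varphi_\pm-\tfrac{\tau\delta}{a}|m'|\,\ell_\pm(e^{\pm\kappa t})<0,\label{Lphi}\\
\Delta z-\ip{X_\pm,\nabla z}=-(\sigma a-\tau z)+O(\beta).\label{Lz}
\end{gather}
For functions $q_\pm$ we have
\begin{equation}\label{Lq}
\LL_+(q\varphi)=\varphi_+\big(\Delta q_++\ip{2\omega_+-X_+,\nabla q_+}\big)+\tfrac12\F_+\varphi_-(q_--q_+)+q_+\LL_+\varphi .
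\end{equation}
Looking at the maximum of $\max(q_+,q_-)$ gives the \emph{maximum principle}: if $\LL_\pm v\ge0$, and $v_\pm\le k\varphi_\pm$ on $\partial\Gamma$ for a constant $k\ge0$, then $v_\pm\le k\varphi_\pm$ on $\Gamma$.

\begin{lem}[Subsolution]\label{lem_sub}
There is an increasing function $F(t)$, independent of $a,\tau,\sigma$, such that on every admissible solution the pair $u_\pm=F'(t)t_\pm$ satisfies $u_\pm\ge3\varphi_\pm$ and
\[
\LL_\pm u\ge c\,u_\pm\big(\beta^2+|Du_\pm|^2/u_\pm^2\big)-Cu_\pm .
\]
\end{lem}
\begin{proof}
The normal components of $\on F$ are $v=(u_+,-u_-)$. Hence
\[
\LL_+u=\LL_+v+\F_+u_-\ge\LL_+v+|\chi_+|^2u_-.
\]
Let $p=F''/F'>0$ and $x=|\chi_+|/t_+$, so that $|\chi_+|^2u_-=\beta^2x^2u_+$. Insert $S=F''dt^2+F'\on^2t$ into \eqref{LV} and \eqref{HX}. The large coefficient $\sigma a-\tau z$ drops out, because $S(\partial_z,\cdot)=0$ and $dz(\on F)=0$, and because it does not occur in $X_+-X_-$.

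The leading terms are $F'''|\nabla t|^2t_+$ and $2F''\chi_+(\nabla t,\nabla t)$. All other terms are $O(\beta^2(1+p+x)u_+)$. As $\beta^2-|\nabla t|^2$ is bounded,
\[
\LL_+u/u_+\ge\beta^2\big[(x-p)^2+p'-C(1+p+x)\big]-C(p^2+|p'|),
\]
where $C$ does not depend on $F$. Choose $p=\exp(k(t-\min_\D t))$ with $k$ large. The bracket is then at least $\frac12(x-p)^2+p\ge c(1+x^2)$. Since $|Du_+|\le C\beta(1+x)u_+$, the inequality follows. For $\LL_-$, apply the same computation to $-v=(-u_+,u_-)$. Finally, multiply $F$ by a large constant.
\end{proof}

From now on, $q_\pm=u_\pm/\varphi_\pm$.

\begin{proof}[Proof of Proposition \ref{prop_ex}]
We first derive a priori estimates for admissible solutions with $\sigma\in[0,1]$.

\emph{Height.} Apply Lemma \ref{lem_touch} with $B=\Omega^\circ$ and constant $\zeta$. At an interior maximum of $f_{-1}$ we get $\tau f_{-1}\le\sigma a+C$. At an interior minimum of $f_1$ we get $\tau f_1\ge\sigma a-C$. Hence $-C\le\tau z\le2a$, and $z\ge0$ if $\sigma=1$.

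\emph{Boundary.} Let $B$ be a component of the open collar and $\zeta=\sigma z_0-\iota L\psi(\rho)$, with $L=C_1a$. Normalize the null normals of the graph of $\zeta$ by the unit normal of $\C$. Then $dz(\ell)\le1/L$. The expansions of the graph differ by $O(1/L)$ from those of the level sets of $\rho$, which are taken outwards if $\iota=-1$ and inwards if $\iota=1$. So $\iota\theta\le-c+C/L$, while $|\ip{X_\pm,\ell}|\le C(\delta+a/L)$ at the heights in question. For large $C_1$ and $a_0$, Lemma \ref{lem_touch} excludes a negative minimum of $\iota(f_\iota-\zeta)$. This proves (ii).

Let $(t',\rho',z')$ be the components of the inward conormal of $\Gamma$ in the orthonormal frame formed by the normal of $\C$, $\partial_\rho$ and $\partial_z$. To first order, (ii) says that $|z'|+\sqrt{t'^2-(\rho'-r)^2}\le Lr$ whenever $|\rho'-r|\le|t'|$. Optimizing in $r$ gives
\[
|z'|+\sqrt{1+L^2}\,|t'|\le L\rho'.
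\]
So a null vector $(\pm1,\cos\vartheta,\sin\vartheta)$ orthogonal to the conormal has $|\sin\vartheta|\ge(1+L^2)^{-1/2}$. Thus $q_\pm\le Ca$ on $\partial\Gamma$.

\emph{Gradient.} Let $0\le\lambda\le1$, and suppose that $e^{-\lambda z}\max(q_+,q_-)$ has an interior maximum, attained by $q_+$, say. At this point $\nabla\log q_+=\lambda\nabla z$, so $|\omega_+|\le|Du_+|/u_+ +1$. Lemma \ref{lem_sub}, \eqref{Lq} and \eqref{Lz} give
\[
-\LL_+\varphi/\varphi_++\lambda(\sigma a-\tau z)\le C_2
\]
for some $C_2\ge1$. By \eqref{Lphi} the first term is at least $c\tau a^{-3/2}q_+$. With $\lambda=0$ we obtain $q_\pm\le Ca^{3/2}/\tau$.

For $\sigma=1$ take $\lambda=2C_2/a$. At an interior maximum we then have $\tau z\ge a/2$, so that $q_+e^{-\lambda z}\le C\tau^{-5/2}e^{-1/\tau}\le C$. This proves (iii).

\emph{Second derivatives.} Let the parameters range in a compact set. We have $c\le\beta^2=\Phi^2q_+q_-/F'^2$, and the unit normal of $N$ is $\frac\Phi2(\ell_+/\varphi_+-\ell_-/\varphi_-)$. So the bound on $q_\pm$ makes $(T,z)$ uniformly Lipschitz and $N$ uniformly spacelike. With $\gamma$ the induced metric, \eqref{sys} is a uniformly elliptic system
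\[
\gamma^{ij}\partial_{ij}(T,z)=\text{a smooth function of the $1$-jet}.
\]
Suppose the second derivatives were unbounded. Rescale at their maximum and use Schauder estimates. The limit is a non-affine, uniformly spacelike Lipschitz graph with $\HH=0$ in $\R^{4,1}$. It is defined over a half-space with constant boundary values, or over $\R^3$.

In the first case, each component $w$ of the graph, normalized to vanish on the boundary $\{x_3=0\}$, solves $\gamma^{ij}\partial_{ij}w=0$. Krylov's estimate \cite[Theorem 9.31]{gt} bounds the oscillation of $w/x_3$ on the half-ball of radius $r$ by $C(r/R)^\epsilon\sup|\nabla w|$ for all $R>r$. So $w$ is linear, a contradiction.

In the second case, use the gauge $\varphi_\pm=\Phi$. Now $F$ is linear, and $q_\pm,\Phi$ are bounded above and below by positive constants. By \eqref{LV} and \eqref{Lq},
\[
\Delta q_++2\ip{\omega_+,\nabla q_+}=\tfrac12|\chi_+|^2(q_++q_-),\qquad|\omega_+|\le C|\chi_+|.
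\]
So $\Delta e^{kq_\pm}\ge c(|\chi_\pm|^2+|\nabla q_\pm|^2)$ for large $k$, which gives $\int_{B_R}|\chi_\pm|^2\le CR$.

At a point with $|\chi_+|\ge|\chi_-|$ and $\chi_+\neq0$, put $y=D|\chi_+|/|\chi_+|$. Lemma \ref{lem_simons} and $\LL_+\varphi=0$ yield
\[
\dive y\ge-\tfrac12|y|^2-P,\qquad\dive\omega_+=-|\omega_+|^2-\tfrac12(|\chi_+|^2+P).
\]
The function $w=\log(|\chi_+|/\Phi)$ has $\nabla w=y-\omega_+$, and therefore $\Delta w\ge-|\nabla w|^2$. Hence $\max_\pm|\chi_\pm|/\Phi$ is subharmonic. The mean value inequality bounds it by $C/R$ for all large $R$, so it vanishes. This is again a contradiction.

\emph{Existence.} Schauder theory now bounds all derivatives. The operator $\LL$ with Dirichlet conditions has index zero, and it is injective by the maximum principle. So the solution $\Omega\times\{0\}$ at $\sigma=0$ continues to $\sigma=1$, smoothly in all parameters.
\end{proof}

\section{The weak flow}\label{sec_weak}
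In this section $\sigma=1$ and $z_0=0$. We write $U_{a,\tau}=f/a$ for the function $f$ of $\Gamma_{a,\tau}$, and extend it by zero outside $\D^\circ$.

\begin{thm}\label{thm_weak}
The limit $U=\lim_{a\to\infty}\lim_{\tau\to0}U_{a,\tau}$ exists and is a continuous function $M\to[0,\infty]$. It is locally Lipschitz on $\D^\circ\cap\{U<\infty\}$. The sets $W_s=\{U\ge s\}$, $s>0$, are compact, and the following holds.
\begin{enumerate}
\item[(i)] For every smooth solution $(E_s)_{0\le s\le s_1}$ of \eqref{mcf} consisting of closed, immersed, spacelike surfaces in $\D^\circ$,
\[
\min_{E_{s_1}}U\ge\min_{E_0}U+s_1,\qquad\max_{J(E_{s_1})}U\le\max_{J(E_0)}U+s_1 .
\]
\item[(ii)] As long as the smooth solution $\Sigma_s$ of \eqref{mcf} starting at $\Sigma_0$ exists, it is untrapped, $U=s$ on $\Sigma_s$, and $W_s=M\setminus I(O_s)$, where $O_s=(\C\setminus\Omega)\cup\bigcup_{r<s}\Sigma_r$.
\end{enumerate}
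\end{thm}

\begin{rem}
We call $(W_s)$ the \emph{weak mean curvature flow} of $\Sigma_0$. By (i), a smooth flow in $\D^\circ$ that starts in $W_s$ stays in the evolving region, and one that starts spacelike separated from it stays so. This is the Lorentzian form of the avoidance principle that defines set-theoretic flows. By (ii), $W_s$ is the domain of dependence of the inside of $\Sigma_s$ until the first singularity.
\end{rem}

The key step is the following monotonicity, which is uniform in the flow time.

\begin{lem}\label{lem_mono}
$U_{a,\tau}$ is nonincreasing in $\tau$, and $e^{C/\sqrt a}(2+U_{a,\tau})$ is nonincreasing in $a$.
\end{lem}
\begin{proof}
The normal components $v$ of $\partial_\tau\Gamma$ vanish on the boundary and satisfy $\LL_\pm v=-\ip{\partial_\tau X_\pm,\ell_\pm}\ge0$. So $v_\pm\le0$, and the first claim follows from \eqref{supp}.

Now let $v$ be the normal components of $a\partial_a\Gamma$, and let $h_\pm=\ell_\pm(e^{\pm\kappa t})\ge cu_\pm$. By \eqref{X} and \eqref{Lphi}--\eqref{Lq},
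\begin{align*}
\LL_\pm v&=-a\varphi_\pm+\delta\tfrac{\tau z}{a}m'h_\pm+\tfrac12\delta mh_\pm,\\
\LL_\pm(z\varphi)&=-a\varphi_\pm+\delta\tfrac{\tau z}{a}m'h_\pm+\varphi_\pm O(\beta+|\omega_\pm|).
\end{align*}
To absorb the error term, let $\Theta(q)=q-\log q$ and $w_\pm=\Theta(q_\pm)\varphi_\pm$. From \eqref{Lq},
\begin{align*}
\LL_+w={}&\Theta'(q_+)\LL_+u+(1-\log q_+)\LL_+\varphi+\varphi_+|\nabla\log q_+|^2\\
&+\tfrac12\F_+\varphi_-\big[\Theta(q_-)-\Theta(q_+)-\Theta'(q_+)(q_--q_+)\big].
\end{align*}
The second and fourth terms are nonnegative, since $q_\pm\ge3$ and $\Theta$ is convex. Moreover $\omega_+=Du_+/u_+-\nabla\log q_+$. So Lemma \ref{lem_sub} gives
\[
\LL_\pm w\ge c\varphi_\pm(\beta^2+|\omega_\pm|^2)-Cu_\pm.
\]
For $\mu>0$ and $0<\nu\le1$, Young's inequality now yields
\[
\LL_\pm\big(v-(1+\nu)z\varphi+\mu w\big)\ge(c\delta-C\mu)u_\pm+(\nu a-C/\mu)\varphi_\pm .
\]
This is nonnegative for $\mu=c'\delta$ and $\nu=C'\delta$, with $c'$ small and $C'$ large. On the boundary $v=0$, $z=0$ and $w_\pm\le Ca\varphi_\pm$. As $w_\pm\ge0$, the maximum principle gives
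\[
v_\pm/\varphi_\pm\le z+C\delta(z+a).
\]
At a minimizer $x$ for $f(y)$ we have $z(x)=f(y)+O(1)$. Thus \eqref{supp} implies $a\partial_aU_{a,\tau}\le Ca^{-1/2}(2+U_{a,\tau})$ in the support sense, and we integrate.
\end{proof}

Hence $U_a=\lim_{\tau\to0}U_{a,\tau}$ and $U=\lim_{a\to\infty}U_a$ exist, and $U\ge0$. Moreover,
\begin{equation}\label{inf}
U(y)=\infty\quad\Longrightarrow\quad U_a(y)=\infty\ \text{ for all }a\ge a_0 .
\end{equation}

Along a null geodesic over $\D$, the norm $\|\ell\|$ changes by a bounded factor. So \eqref{supp} and Proposition \ref{prop_ex}(iii) give $\|dU_{a,\tau}\|\le Ce^{CU_{a,\tau}}$ in $\D^\circ$.

Every point of $\D^\circ$ close enough to $\partial\D$ lies on a causal curve through $\{\rho<\epsilon\}$. This curve meets $N$, so Proposition \ref{prop_ex}(ii) gives $-C/a\le U_{a,\tau}\le C\epsilon$ at such a point.

This proves the continuity statements of Theorem \ref{thm_weak}. It also provides $a_j\to\infty$ and $\tau_j\le1/a_j$ such that $U_j=U_{a_j,\tau_j}$ satisfies $\arctan U_j\to\arctan U$ uniformly on $M$.

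\begin{proof}[Proof of Theorem \ref{thm_weak}(i)]
Fix $\epsilon\in(0,1)$, and let $(a,\tau)=(a_j,\tau_j)$ with $j$ large. Let $\nu$ be a unit normal of $E_s$ orthogonal to $\partial_t$; its sign plays no role. For fixed $s$, the points $y=\exp(r\nu)$ with $|r|$ small form a spacelike hypersurface $B_s$. It is foliated by surfaces $E_{s,r}$, and orthogonally to these by geodesics. We have $\partial_sy=\HH(E_{s,r})+O(r)$.

With a constant $k$ to be chosen, put
\[
L=\delta e^{k(s_1-s)},\qquad\xi=r/L\in(-\tfrac\pi2,\tfrac\pi2),\qquad\zeta=(1-\iota\epsilon)as+\iota L\log\cos\xi .
\]
We claim that the minimum of $\iota(f_\iota-\zeta)$ over this family of tubes is attained at $s=0$. For $\iota=1$ we may assume $\min_{E_{s_1}}U<\infty$. Then $f\le Ca$, and so $\tau f\le C$, at the minimum. Here $C$ may depend on the flow $E_s$, but not on $k$ or $j$.

Suppose the minimum is attained with $s>0$. Normalize $\ell$ by the unit normal of $B_s$, so that $dz(\ell)=\cos\xi$ and $\|\ell\|\le C$. The graph of $\zeta$ over $B_s$ has expansion
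\[
\theta=-\ip{\HH(E_{s,r}),\ell}+\iota L^{-1}\cos\xi .
\]
Minimality in $s$ and \eqref{supp} give $\iota(\ip{\partial_sy,\ell}+\zeta_s\cos\xi)\ge0$. Since $-\log\cos\xi\le\frac12\xi\tan\xi$, we also have
\[
\iota\zeta_s\le(\iota-\epsilon)a-\tfrac k2L\xi\tan\xi .
\]
Finally, $\iota\ip{X_\pm,\ell}\ge(\iota a-C)\cos\xi-C\delta$. Lemma \ref{lem_touch} therefore implies
\[
0\le(C+\sqrt a-\epsilon a)\cos\xi-\tfrac k2L\,\xi\sin\xi+CL .
\]
Choose $k$ such that $\frac k2\xi\sin\xi>C$ for $|\xi|\ge\pi/4$. For large $a$ the right hand side is then negative for all $\xi$. This proves the claim.

The case $\iota=1$ gives the first inequality as $j\to\infty$ and $\epsilon\to0$. The case $\iota=-1$ gives the second, once we note that for compact $A\subset\D^\circ$
\[
\sup_{J(A)\cap\D^\circ}f\le\max_Af_{-1}\le\sup_{J(A)\cap\D^\circ}f+C.
\]
This holds because every inextendible causal curve through $A$ meets $N$, where $f=z$.
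\end{proof}

For part (ii), and again in Section \ref{sec_conv}, we need to recover $W_s$ from a surface that bounds it. By \eqref{sys},
\begin{equation}\label{flux0}
-\Delta z=\tfrac12(\theta_+\varphi_-+\theta_-\varphi_+)\ge\tfrac a2\Phi^2+c\delta\Phi\qquad\text{where }\tau z\le a/2 .
\end{equation}

\begin{lem}\label{lem_enclose}
Let $O$ be an achronal set with $\C\setminus\Omega\subseteq O\subseteq(\C\setminus\Omega)\cup\D$ and $\pi(O)$ open. If $U\ge s$ on $\partial O:=\overline O\setminus O$ for some $s\in(0,\infty]$, then $\{U<s\}\subseteq I(O)$.
\end{lem}
\begin{proof}
Let $U(y)<s'<s$. Take $j$ so large that $U_j(y)<s'$ and $U_j>s'$ on $\partial O$. Extend $z$ by zero to all of $N$. No point of $Z=N\cap\{z<a_js'\}$ is causally related to $\partial O$. On the other hand, some $x\in Z$ is causally related to $y$. As $N$ is acausal, we may move $x$ slightly so that $x$ and $y$ lie on an inextendible timelike curve $\gamma$.

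By \eqref{flux0}, $z$ has no interior local minimum in $Z$. So a path in $Z$ joins $x$ to $\C\setminus\Omega$. Its projection avoids $\pi(\partial O)$, whence $\pi(x)\in\pi(O)$.

Say that $x$ lies on or above $O$, and follow $\gamma$ from $x$ to the past. Its projection cannot leave $\pi(O)$ before $\gamma$ meets $O$, since otherwise a point of $\partial O$ would lie in $J^-(x)$. As $t\to-\infty$ along $\gamma$, the curve does meet $O$. Hence $y\in I(O)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_weak}(ii)]
By Lemma \ref{lem_lin} with $X_\pm=0$, the expansions solve $\partial_s\theta_\pm=\LL_\pm\theta$ with $\F_\pm\ge0$. So they remain positive. The surfaces thus sweep out an immersed spacelike hypersurface, and they lie in $\D^\circ$ for small $s>0$.

As long as they stay in $\D^\circ$, apply (i) on $[\epsilon,s]$ and let $\epsilon\to0$. Since $U$ is continuous and vanishes on $J(\Sigma_0)$, we find $U=s$ on $\Sigma_s$ and $U\le s$ on $J(\Sigma_s)$. By continuity of $U$, the surfaces therefore never leave $\D^\circ$.

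It also follows that $\Sigma_r$ and $\Sigma_{r'}$ are not causally related for $r\ne r'$. By perturbing $r$, we see that $O_s$ is achronal. Now $I(O_s)\subseteq\{U<s\}$, and the reverse inclusion is Lemma \ref{lem_enclose}.
\end{proof}

\section{Curvature estimates}\label{sec_curv}
We keep $\sigma=1$ and allow all boundary values $z_0$. Unless stated otherwise, we use the gauge $\varphi_\pm=\Phi$, in which $\omega_\pm=\nabla\log\Phi\pm\alpha$.

Integrating \eqref{flux0} gives, for almost every $h<1/\tau$,
\begin{equation}\label{flux}
\int_{\{z=h\}}|\nabla z|+\int_{\{z<h\}}\big(\tfrac a2\Phi^2+c\delta\Phi\big)\le|\Sigma_0| .
\end{equation}
Since $|\nabla z|^2+\Phi^2=1$, slabs of bounded height in $\{z<1/\tau\}$ have bounded volume.

\begin{prop}\label{prop_3d}
On $\Gamma_{a,\tau}\cap\{1\le z\le1/\tau-1\}$ we have $A_++A_-+|\omega_+|+|\omega_-|\le C_a$, with $C_a$ independent of $\tau$.
\end{prop}
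\begin{proof}
In this proof, $\lesssim$ and $O_a$ allow constants that depend on $a$. Put
\[
|u|^2=u_+^2+u_-^2,\qquad Q^2=A_+^2+A_-^2,\qquad|\omega|=|\omega_+|+|\omega_-|.
\]
Let $\eta(z)$ be a cutoff equal to $1$ for $|z-h|\le\frac12$ and supported in $|z-h|<1$, where $1\le h\le1/\tau-1$. Note that $|\nabla\eta|\le C$. By \eqref{Lphi} and Proposition \ref{prop_ex}(iii),
\begin{equation}\label{jac}
\dive\omega_\pm+|\omega_\pm|^2-\ip{X_\pm,\omega_\pm}+\tfrac12\F_\pm+c_\pm=\LL_\pm\varphi/\Phi=O_a(1).
\end{equation}
The average of these two equations gives
\begin{equation}\label{stab}
\Delta\log\Phi+|\nabla\log\Phi|^2+|\alpha|^2+\tfrac14|\chi_++\chi_-|^2\lesssim\beta|\omega|+\beta^2 .
\end{equation}

We have $2\ip{\on t,\HH}=\theta_+t_--\theta_-t_+=O(\delta\beta^2)+O_a(\beta)$. So for large $a_0$, the choice of $\kappa$ gives $\Delta e^{\kappa t}\ge c\beta^2-C_a$. Testing this inequality and then \eqref{stab} with $\eta^2$ yields
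\begin{equation}\label{L2}
\int\eta^2(\beta^2+|\omega|^2)\lesssim1 .
\end{equation}

\emph{Step 1: $\int\eta^4|u|^4\lesssim1$.} Put
\[
p_\pm=\delta me^{\pm\kappa t},\qquad\varrho=\Phi^2e^{-(p_++p_-)/2},\qquad B=2\alpha-\tfrac12\nabla(p_+-p_-).
\]
Then $X_\pm^\top=\nabla p_\pm+O_a(1)$, so $2\omega_\pm-X_\pm^\top=\nabla\log\varrho\pm B+O_a(1)$. Both $c_+-c_-$ and $\Delta p_\pm$ are $O(\delta\beta^2)+O_a(\beta)$. The difference of the equations \eqref{jac} therefore reads
\[
\varrho^{-1}\dive(\varrho B)=\tfrac12(\F_--\F_+)+O(\delta\beta^2)+O_a(\beta+|\omega|).
\]
By \eqref{Lq},
\[
\LL_\pm u/\Phi=\varrho^{-1}\dive(\varrho\nabla q_\pm)\pm\ip{B,\nabla q_\pm}+\tfrac12\F_\pm(q_\mp-q_\pm)+O_a(|\nabla q_\pm|+q_\pm).
\]
Multiply by $\eta^4\varrho q_\pm$, add the two equations, and integrate by parts. The terms containing $\F_\pm$ combine to $-\frac14(q_+-q_-)^2(\F_++\F_-)$. The remaining terms with $\nabla q_\pm$ are absorbed by $-\varrho|\nabla q_\pm|^2$. Estimating the left hand side by Lemma \ref{lem_sub}, we obtain
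\[
c\int\eta^4\big[\beta^2|u|^2+(u_+-u_-)^2(\F_++\F_-)\big]\le\int|u|^2\big[C\delta\eta^4\beta^2+C_a\eta^3(\beta+|\omega|)+C_a\eta^2\big].
\]
For large $a_0$ the first term on the right is absorbed. Since $\F_++\F_-\ge c\delta|u|^2$ and $\beta^2\ge cu_+u_-$, the left hand side is at least $c\delta\int\eta^4|u|^4$. Young's inequality and \eqref{L2} finish this step.

\emph{Step 2: $\int\eta^4Q^{7/2}\lesssim1$.} Write $\chi=\chi_+$, $A=A_+$ and $y=\nabla\log A$. From \eqref{sys} we have $|\theta_\pm|\lesssim t_\pm$ and $|\mathcal E|\lesssim\beta A$. Moreover $\ip{\chi,D\chi}=A^2(y+\alpha+O(\beta))$. So Lemma \ref{lem_simons} gives
\[
\tfrac43|y+\alpha|^2\le\tfrac9{10}|D\chi|^2/A^2+C_a\beta^2 .
\]
Multiply the Simons identity by $\eta^4A^{-1/2}$. Integrate by parts on the left and in the term $\chi*D\mathcal E$, noting that $D_i\xi_i=\dive\xi+2\ip{\alpha,\xi}$ for a one-form $\xi$ quadratic in $\ell_+$. The result is
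\[
\int\eta^4A^{3/2}\Big[\tfrac43|y+\alpha|^2-\ip{y+\alpha,\tfrac12y+2\alpha}-P\Big]\lesssim\mathcal R,
\]
where
\[
\mathcal R=\int A^{3/2}\big[\eta^4|u|Q+(\eta^4\beta+\eta^3)(|y|+|\omega|)+\eta^2\big].
\]
Here we replaced $P|\chi|^2/A^2$ by $P$, at a cost of at most $t_+|\chi_-|$. Testing \eqref{stab} with $\eta^4A^{3/2}$ gives
\[
\int\eta^4A^{3/2}\Big[|\nabla\log\Phi-\tfrac34y|^2-\tfrac9{16}|y|^2+|\alpha|^2+\tfrac14|\chi_++\chi_-|^2\Big]\lesssim\mathcal R .
\]
Add $\frac{11}{10}$ times this inequality to the previous one. The sum of the brackets is at least
\[
\tfrac{103}{480}|y|^2+\tfrac16\ip{y,\alpha}+\tfrac{13}{30}|\alpha|^2+|\nabla\log\Phi-\tfrac34y|^2+\tfrac1{20}(|\chi_+|^2+|\chi_-|^2).
\]
This is positive definite, so it absorbs the terms of $\mathcal R$ containing $y$ and $\omega$. Adding the same estimate for $\chi_-$, we get
\[
\int\eta^4Q^{7/2}\lesssim\int\big(\eta^4|u|Q^{5/2}+\eta^2Q^{3/2}\big),
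\]
and Young's inequality together with Step 1 applies.

\emph{Step 3: the pointwise bound.} Suppose that $Q+|\omega|$ is unbounded along a sequence of solutions. Maximizing $(\frac12-|z-h|)(Q+|\omega|)$ gives points $x_j$ with $\lambda=(Q+|\omega|)(x_j)\to\infty$, such that $Q+|\omega|\le2\lambda$ on intrinsic balls of radius $R_j/\lambda$, where $R_j\to\infty$. These balls lie in $\{\eta=1\}$. Rescale lengths by $\lambda$.

At any point of such a ball, the frame $(e_i,\ell_\pm)$ arises from a bounded frame by a boost of size $O(\lambda)$ and a rotation. This stretches both vectors and bivectors by at most $O(\lambda)$. So the components of $\on^k\Rm$ are $O(\lambda^{k+2})$ in this frame and in its parallel translates along short radial geodesics. In the corresponding rescaled normal coordinates, the metric, the function $t$ and the one-forms $\ip{X_\pm,\cdot}$ are therefore bounded in every $C^k$ on a ball of fixed size.

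The rescaled $\chi_\pm$ and $\alpha$ are bounded. So $\Gamma$ is a graph of fixed size with bounded $C^2$-norm in these coordinates, and \eqref{sys} bounds its higher derivatives. In particular, small balls have definite volume and $Q/\lambda$ is uniformly Lipschitz. The forms $\omega_\pm/\lambda$ are uniformly H\"older continuous, by \eqref{jac} and $d\omega_\pm=\pm d\alpha=O(Q^2)$.

By Step 2, the rescaled integral of $(Q/\lambda)^{7/2}$ is $O_a(\lambda^{-1/2})$. Hence $Q/\lambda\to0$ locally uniformly. A subsequence converges to a complete flat $3$-manifold carrying closed forms $\omega_\pm$ with $\dive\omega_\pm+|\omega_\pm|^2=0$. On its universal cover, these are logarithmic differentials of positive harmonic functions, so they vanish. This contradicts the choice of $\lambda$.
\end{proof}

We can now describe how the solutions blow up as $\tau\to0$. Let $\K$ denote the Gauss curvature.

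\begin{prop}\label{prop_end}
Fix $a$, and suppose that $\max z\to\infty$ along a sequence $\tau\to0$. Then a subsequence of $(T,z)$ converges to a continuous map $(T_a,z_a):\Omega\to\R\times[0,\infty]$. As $h\to\infty$, the level sets $\{z_a=h\}$ in the graph of $T_a$ converge smoothly to a nonempty, closed, immersed, spacelike surface $S_a$. It lies in a compact subset of $\D^\circ$ independent of $a$, and
\[
|S_a|\le|\Sigma_0|,\qquad\theta_\pm=2\delta\,\ell_\pm(e^{\pm\kappa t}).
\]
For all functions $\eta$ on $S_a$, with $C$ independent of $a$,
\begin{gather}
\int\big(\beta^2+|\chi_+||\chi_-|+P\big)\eta^2\le C\int\big(|\nabla\eta|^2+\eta^2\big),\label{s1}\\
\int\big(\tfrac43|\nabla\eta|^2+(\K+C)\eta^2\big)\ge0.\label{s2}
\end{gather}
\end{prop}
\begin{proof}
The functions $T$ are uniformly Lipschitz, and by Proposition \ref{prop_ex}(iii) so are the functions $e^{-Cz/a}$. This gives the limit, and $z_a$ takes all values in $[0,\infty]$ because $\Omega$ is connected. By Proposition \ref{prop_3d}, the part $\{1<z_a<\infty\}$ is a smooth solution $\Gamma_a$ with $\tau=0$. It has bounded geometry, and $\|\ell_\pm\|$ and $|\nabla\log\Phi|$ are bounded. Hence $|\nabla^kz|\le C_{a,k}\Phi$ for $k\ge2$ and $z\ge2$.

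By \eqref{flux} we have $\int_{\Gamma_a}\Phi<\infty$. Thus $\max_{\{z=h\}}\Phi$ tends to zero and is integrable in $h$. The $M$-component of $\nabla z/|\nabla z|^2$ is $O_a(\Phi)$. So the level sets, parametrized by the flow of this field, converge smoothly to some $S_a$, and $\Gamma_a$ is asymptotic to $S_a\times\R$. The equation and the area bound follow from \eqref{sys} and \eqref{flux}. By Proposition \ref{prop_ex}(ii), $S_a$ lies in the domain of dependence of $\Omega\setminus\{\rho<\rho_0/2\}$.

On $S_a$ we have $\Delta e^{\kappa t}\ge c\beta^2-C$, which gives
\begin{equation}\label{hardy}
\int\beta^2\eta^2\le C\int(|\nabla\eta|^2+\eta^2).
\end{equation}
Next, average \eqref{jac} on $\Gamma_a$, where its right hand side vanishes. For large $z$, with $C$ independent of $a$, we find
\[
\Delta\log\Phi+\tfrac9{10}|\nabla\log\Phi|^2+\mathcal V\le a\ip{\nabla z,\nabla\log\Phi}+C\delta\beta^2+C,
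\]
where $\mathcal V=\frac14|\chi_++\chi_-|^2+\Rm(\nu,e_i,\nu,e_i)$ and $\nu=\frac12(\ell_++\ell_-)$.

Up to errors that vanish as $z\to\infty$, we may compute $\mathcal V$ on $S_a$. There the energy condition gives
\[
\mathcal V\ge\tfrac12(|\chi_+||\chi_-|+P)-C\beta^2.
\]
With $n=\frac12(\ell_+-\ell_-)$, the Gauss equation and \eqref{nec} also give
\[
\mathcal V=\tfrac14(|\chi_+|^2+|\chi_-|^2)+\tfrac12\theta_+\theta_-+G(n,n)-\K\ge-\K-C .
\]

Transplant $\eta$ to the level sets, multiply the differential inequality by $\eta^2$, integrate over $h_0\le z\le h$, divide by $h$, and let $h\to\infty$. The boundary terms from the Laplacian are bounded. The term with $a$ has nonpositive upper limit: it integrates to $a\int_{\{z=h\}}\eta^2\log\Phi\le0$, up to a constant and an error density of size $O_a(\Phi+\Phi|\log\Phi|)$. So both lower bounds $\mathcal V_0$ for $\mathcal V$ satisfy
\[
\int_{S_a}\mathcal V_0\eta^2\le\tfrac{10}9\int_{S_a}|\nabla\eta|^2+C\int_{S_a}(\delta\beta^2+1)\eta^2.
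\]
With \eqref{hardy} and large $a_0$, this proves \eqref{s1} and \eqref{s2}.
\end{proof}

The constant in Proposition \ref{prop_3d} depends on $a$, because Step 1 used the strict inequality \eqref{snec}. For the surfaces $S_a$ we remove this dependence by a two-dimensional argument. The next lemma is a version of an argument of Fischer-Colbrie \cite{fc} that allows for collapsing.

\begin{lem}\label{lem_cut}
Given $K_0,\mu>0$, there is $\epsilon>0$ with the following property. Let $S$ be a closed, connected surface with $|\K|\le K_0$ and $-\frac43\Delta+\K+\epsilon\ge0$, and let $x\in S$. Then some Lipschitz function $\eta$ with $\eta=1$ on $B_1(x)$ satisfies
\[
\int(|\nabla\eta|^2+\epsilon\eta^2)\le\mu|B_1(x)|.
\]
\end{lem}
\begin{proof}
Here constants depend on $K_0$, and $\epsilon\le1$. Let $e^{3v/4}$ be the first eigenfunction, normalized by $v(x)=0$. Elliptic estimates, applied on balls in the tangent spaces, give $|\nabla v|\le C$. The conformal metric $\hat\gamma=e^{2v}\gamma$ has curvature
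\[
\hat\K\ge\tfrac34|\nabla v|_{\hat\gamma}^2-\epsilon e^{-2v}.
\]

Given a large $\hat R$, we claim that $\hat B_{\hat R}(x)\subseteq B_R(x)$ for some $R=R(\hat R)$, once $\epsilon$ is small. Otherwise there is a $\hat\gamma$-minimizing geodesic from $x$ with $\hat\gamma$-length $l\le\hat R$ and $\gamma$-length $R\ge1$. Parametrize it by $\hat\gamma$-arclength $s$. Then $l\ge2c$, and $|v|\le C$ on $[0,c]$. The second variation formula gives
\[
\tfrac34\int v'^2\xi^2\le\int\big(\xi'^2+\epsilon e^{2CR}\xi^2\big)\qquad\text{if }\xi(0)=\xi(l)=0.
\]
Take $\xi=\sqrt{l-s}$ on $[c,l-r]$, and let $\xi$ be linear on the two remaining intervals. If $\epsilon e^{2CR}\le\hat R^{-2}$, then
\[
\int_c^{l-r}v'^2(l-s)\,ds\le\tfrac13\log(\hat R/r)+C(\hat R).
\]
By Cauchy--Schwarz, $|v(l-r)|\le\frac23\log(\hat R/r)+C(\hat R)$. Thus $R=\int_0^le^{-v}\le C(\hat R)$, and any larger $R$ proves the claim.

Now $\hat\K\ge-\hat R^{-2}$ on $\hat B_{\hat R}(x)$. Bishop--Gromov comparison gives $|\hat B_r(x)|_{\hat\gamma}\le Cr^2|B_1(x)|$ for $1\le r\le\hat R$. The logarithmic cutoff in $\hat\gamma$ therefore has Dirichlet energy at most $C|B_1(x)|/\log\hat R$. Also $\int\eta^2\le|B_R(x)|\le C(R)|B_1(x)|$. Choose first $\hat R$ and then $\epsilon$.
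\end{proof}

\begin{prop}\label{prop_2d}
On $S_a$ we have $A_+A_-\le C$, with $C$ independent of $a$.
\end{prop}
\begin{proof}
Suppose that $\lambda^2=\max A_+A_-$ is unbounded, and rescale lengths by $\lambda$. Then $A_+A_-\le1$, with equality at some point $x$, and so $\beta\le1$ and $|\K|\le C$. Put $\epsilon=C\lambda^{-2}$ and $\mathcal I(\eta)=\int(|\nabla\eta|^2+\epsilon\eta^2)$. The left hand side of \eqref{s1} is at most $C\mathcal I(\eta)$, and by \eqref{s2} Lemma \ref{lem_cut} applies.

Let $w_\pm$ be the $(2,0)$-parts of $\chi_\pm$; the surface is orientable because $M$ is. The Codazzi equation and $|D\theta_\pm|\le C\beta A_\pm$ give $|\bar\partial w_\pm|\le C\beta A_\pm$ with respect to $D$. Hence the four gauge invariant tensors
\[
w=w_+w_-,\qquad w_+t_-,\qquad t_+w_-,\qquad t_+t_-
\]
are bounded and satisfy $|\bar\partial(\cdot)|\le C\beta$. So they are uniformly H\"older continuous in conformal charts on a ball in $T_xS_a$. As $|\theta_\pm|\le Ct_\pm$, the sum of their norms is comparable to $A_+A_-$. Consequently $A_+A_-\ge c$ on $B_c(x)$.

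The Bochner formula for the quartic differential $\eta w$ gives
\[
\int\K|w|^2\eta^2\le C\int|\bar\partial(\eta w)|^2\le C\mathcal I(\eta).
\]
By the Gauss equation, $\K\ge c|w|-\frac12(|\chi_+||\chi_-|+P)-C\beta^2$. With \eqref{s1} it follows that $\int|w|^3\eta^2\le C\mathcal I(\eta)$.

Next, $\nabla^2t=\frac12(t_-\chi_+-t_+\chi_-)+O(\beta^2)$ and $\Delta t=O(\beta^2)$. The Bochner formula for $t$ and \eqref{s1} give $\int|\nabla^2t|^2\eta^2\le C\mathcal I(\eta)$. Moreover,
\[
t_-^2|\chi_+|^2+t_+^2|\chi_-|^2=|t_-\chi_+-t_+\chi_-|^2+2\beta^2P\le C(|\nabla^2t|^2+\beta^2).
\]
Altogether, $\int(A_+A_-)^3\eta^2\le C\mathcal I(\eta)$. For the function $\eta$ of Lemma \ref{lem_cut}, this says $c|B_c(x)|\le C\mu|B_1(x)|$. For small $\mu$, this contradicts Bishop--Gromov comparison.
\end{proof}

\section{Convergence to the outermost extremal surface}\label{sec_conv}
\begin{thm}\label{thm_main}
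Let $(M,g)$ be an oriented, globally hyperbolic $3+1$-spacetime satisfying the null energy condition, and let $\Sigma_0=\partial\Omega$ satisfy Assumption \ref{ass}. Let $(W_s)$ be the weak mean curvature flow of $\Sigma_0$ and $W_\infty=\bigcap_sW_s$. Then $W_\infty$ contains every closed, immersed, spacelike extremal surface in $\D^\circ$, and exactly one of the following holds.
\begin{enumerate}
\item[(i)] $W_s=\emptyset$ for all large $s$.
\item[(ii)] $W_s\to W_\infty$ in the Hausdorff distance, and $W_\infty$ is the domain of dependence of the region enclosed by a nonempty, smooth, closed, embedded, spacelike surface $S$ with $\HH=0$ and $|S|\le|\Sigma_0|$. More precisely, there is an achronal Lipschitz graph $N\supseteq S\cup(\C\setminus\Omega)$ over $\C$ such that
\[
W_\infty=M\setminus I(O)\qquad\text{and}\qquad S=\partial O,
\]
where $O$ is the union of the components of $N\setminus S$ that meet $\C\setminus\Omega$.
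\end{enumerate}
If $\Sigma_0$ is disconnected, then (ii) holds.
\end{thm}

\begin{rem}
The flow thus vanishes if and only if $\D^\circ$ contains no closed extremal surface, and $W_\infty$ does not depend on the choices made in \eqref{X}. The enclosed region $N\setminus O$ may be $S$ itself. This happens when two spheres on opposite sides of the Schwarzschild throat flow to the bifurcation sphere.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm_main}]
A closed extremal surface $E\subset\D^\circ$ is a stationary solution of \eqref{mcf}. So Theorem \ref{thm_weak}(i) gives $U=\infty$ on $E$, which is the first assertion.

Suppose now that the hypothesis of Proposition \ref{prop_end} holds for all $a\ge a_0$. By Proposition \ref{prop_2d}, $\beta$ is uniformly bounded on $S_a$, and so are $\chi_\pm$ in the gauge $t_+=t_-$. The surfaces $S_a$ have bounded area and lie in a fixed compact subset of $\D^\circ$. By elliptic regularity, a sequence $S_a$ with $a\to\infty$ converges smoothly to a nonempty, closed, immersed extremal surface in $\D^\circ$.

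If $\Sigma_0$ is disconnected, we apply this with $z_0=1/\tau$ on one component, and conclude that $W_\infty\ne\emptyset$. If $W_\infty=\emptyset$, then (i) holds, because the $W_s$ are compact and nested. It remains to prove (ii) when $W_\infty\ne\emptyset$. Hausdorff convergence holds for any nested family of nonempty compact sets.

Take $z_0=0$. By \eqref{inf}, the hypothesis of Proposition \ref{prop_end} holds for all $a$. Let $S'$ be the image of the limit immersion; then $|S'|\le|\Sigma_0|$. Along a subsequence, the graphs of $T_a$, extended by zero, converge to an achronal Lipschitz graph $N\supseteq S'$.

We show that $S'$ is embedded. Two sheets through a common point are smooth limits of disjoint discs in a common acausal slice. In normal exponential coordinates around the first disc, the second therefore has spacelike position vector. Up to a change of orientation, both null components $v_\pm$ of this vector are positive. In the limit $v_\pm\ge0$, with equality at the common point. So the sheets are tangent there, and the second is a normal graph over the first.

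Since both sheets are extremal, $v=(v_+,v_-)$ satisfies $|\Delta v|\le C(|v|+|\nabla v|)$ for a smooth metric. By Hartman--Wintner \cite{hw}, such a function either vanishes identically near a zero, or is asymptotic there to a nonzero homogeneous harmonic polynomial. The latter is incompatible with $v_\pm\ge0$, so the sheets coincide.

Let $O$ be the union of the components of $N\setminus S'$ that meet $\C\setminus\Omega$. Since $U=\infty$ on $S'$, Lemma \ref{lem_enclose} gives $\{U<\infty\}\subseteq I(O)$.

Conversely, let $y\in I(O)\cap\D^\circ$, so that $y$ is equal or timelike related to some $x\in O$. A path in $\C$ joins $\pi(x)$ to $\C\setminus\Omega$ and avoids $\pi(S')$. For large $a$ in our sequence, it also avoids $\pi(S_a)$, which contains the boundary in $\Omega$ of $\{z_a<\infty\}$. Hence $z_a(\pi(x))<\infty$.

For large $a$, and then small $\tau$, the point of the slice of $\Gamma_{a,\tau}$ over $\pi(x)$ is causally related to $y$. So $U_a(y)<\infty$, and \eqref{inf} gives $U(y)<\infty$.

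Thus $W_\infty=M\setminus I(O)$. The set $S=\partial O$ is a union of components of $S'$. It is nonempty, since otherwise $O=N$ and $W_\infty=\emptyset$.
\end{proof}

\section{Comments}\label{sec_comments}
Theorem \ref{thm_main} describes the limit of the flow, but not its singularities at finite times. We have not shown that the flow is smooth for large times, as it is in the Riemannian case \cite{white}. Nor have we shown that it is the only family with the properties in Theorem \ref{thm_weak}, although its smooth part and its limit are canonical.

Compactness of $\D$ keeps the flow away from spacetime singularities. It would be interesting to replace it by barriers of the kind used by Wall \cite{wall}, and to treat surfaces anchored at an anti-de Sitter boundary.

Finally, the dimension enters essentially only in Section \ref{sec_curv}, where the exponent $7/2$ must exceed $\dim\Gamma$ and Proposition \ref{prop_2d} uses complex analysis. The Riemannian case suggests that the limit should be smooth in spacetimes of dimension at most $8$. We leave this open.

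\end{document}
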